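\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbf P^1}
\newcommand{\gen}{\mathfrak g}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\fix}{fix}

\title[The degrees of exceptional rational functions]{Fixed-point-free cosets in odd dimension and the degrees of exceptional rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the set of degrees of exceptional rational functions over every
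finite field. Over a field of odd order, an exceptional rational function of
degree $n$ exists if and only if the exponent of $2$ in $n$ is even. In
characteristic two every degree occurs, and a separable example exists if and
only if $n\not\equiv2\pmod4$. This is the analogue for rational functions of
the Carlitz--Wan theorem on polynomials. It also decides in which degrees
permutation rational functions exist over large finite fields. The proof rests
on a theorem about irreducible linear groups of odd dimension over $\F_2$: if
such a group has a fixed-point-free coset in its normalizer, then the nonzero
vectors of some three-dimensional subspace all have the same stabilizer. No
assumption is made on the ramification or the monodromy group, and the degree
is not required to be large. We use the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

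Let $k=\F_q$ have characteristic $p$. A nonconstant $f\in k(X)$ is called a
\emph{permutation rational function} when it is bijective on $\PP(k)$, and
\emph{exceptional} when it is bijective on $\PP(\F_{q^m})$ for infinitely many
$m$. Every exceptional function is a permutation rational function, and the
converse holds once $q$ is large compared with the degree \cite{Cohen,GTZ}. A
composition is exceptional exactly when its factors are
\cite[Lemma~1.1]{DZnew}. Exceptional functions are therefore built from
\emph{indecomposable} ones, those of degree greater than one that are not
compositions over $k$ of functions of smaller degree. The first question about
them is which degrees occur. We write $v_2(n)$ for the exponent of $2$ in a
positive integer $n$.

For polynomials the answer is known. Carlitz conjectured in 1966 that
exceptional polynomials over fields of odd order have odd degree, and
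Fried--Guralnick--Saxl \cite{FGS} proved this. Lenstra then proved the stronger
Carlitz--Wan conjecture, which shows that the degrees of exceptional
polynomials over $\F_q$ are the integers prime to $q-1$; see \cite{CohenFried}.
A classification of the polynomials themselves was recently completed by Fan
\cite{FanPoly}.

Rational functions behave differently, and they have been studied degree by
degree. Ferraguti--Micheli \cite{FM} treated degree three and showed that there
is no separable example of degree six. Hou \cite{Hou} and Ding--Zieve
\cite[Theorem~1.4]{DZ} treated degree four, where examples exist over every
finite field. Tang--Fan \cite{TangFan} classified degree five. For odd $q$,
Ding--Zieve excluded the degrees $2$, $8$, $32$, and $128$
\cite[Lemma~1.2 and Theorems~1.7, 1.8, 1.11]{DZ}. By a computer search of
primitive groups, they also showed that an indecomposable example of
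non-prime-power degree below $4096$ must have one of eleven degrees
\cite[Theorem~1.12]{DZ}. We show that the gaps at $2,6,8,32,128$ are instances
of one rule: \emph{for odd $q$, the degree $n$ occurs if and only if $v_2(n)$
is even.}

The obstruction is global. The proof of the Carlitz--Wan conjecture takes place
at the totally ramified point at infinity, and for a rational function it
restricts only the ramification indices at rational points
\cite[Corollary~3.2]{DXZ}. Nor does the rule follow from group theory alone.
Over every field of odd order there is an exceptional cover of $\PP$ of degree
eight whose source has genus seven; see Remark~\ref{rem:genus-seven}. The
difficulty is thus to use the genus-zero condition for an arbitrary affine
monodromy group of degree $2^d$, with arbitrary wild ramification.

We begin with the linear statement that makes this possible. Let $V$ be a
finite $\F_2$-vector space and let $H\leq\GL(V)$. A subspace $U\subseteq V$ is
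\emph{$H$-uniform} if $\dim U=3$ and the seven nonzero vectors of $U$ have the
same stabilizer in $H$. A coset $\sigma H\subseteq\GL(V)$ is
\emph{fixed-point-free} if none of its elements fixes a nonzero vector.

\begin{thm}[Fixed-point-free cosets]
\label{thm:coset}
Let $V$ be an $\F_2$-vector space of odd dimension, let $H\leq\GL(V)$ be
irreducible, and let $\sigma\in\GL(V)$ normalize $H$. If $\sigma H$ is
fixed-point-free, then $V$ has an $H$-uniform subspace.
\end{thm}

Exceptionality provides a fixed-point-free coset, whereas genus zero forbids a
uniform subspace in the dual of the translation module. Together with a
separate argument for reducible modules, this yields the following theorem.

\begin{thm}[Parity of indecomposable degrees]
\label{thm:parity}
Let $f\in\F_q(X)$ be indecomposable and exceptional of degree $n$. If $v_2(n)$
is odd, then $q$ is even and $n$ is a power of $2$.
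\end{thm}

The closest precursor is the work of Guralnick--M\"uller--Saxl
\cite[Theorem~1.4]{GMS} on the corresponding classification over number
fields. Every degree in their list has even $v_2$. Their genus arguments rest
on branch cycles, and so apply to tame maps but not to wild ones. Wild
indecomposable exceptional functions do exist beyond polynomials
\cite{DZnew}, and Fan \cite{FanZero,FanOne} has classified the indecomposable
exceptional functions whose Galois closure has genus at most one.

We use the classification of almost simple exceptional groups in \cite{GMS},
and Section~\ref{sec:monodromy} follows their reduction to that case. The study
of an affine cover through the characters of its translation group goes back to
Guralnick--Thompson \cite{GT} and Guralnick--M\"uller \cite{GM}. Counting
eigenvectors to find a regular orbit is also a standard method; see \cite{HLS}.
A related problem on cosets without the eigenvalue one, for real
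representations of odd dimension, was solved by Hiss--Lutowski \cite{HL}; we do
not use their result. The new steps are Theorem~\ref{thm:coset} and the
arguments of Sections~\ref{sec:homogeneous} and~\ref{sec:inhomogeneous}. They
require no enumeration of wild ramification types.

We can now state the determination of the degrees.

\begin{thm}[The degrees of exceptional rational functions]
\label{main}
Let $k=\F_q$ and let $n\geqslant1$.
\begin{enumerate}
\item[(1)] If $q$ is odd, there is an exceptional $f\in k(X)$ of degree $n$ if
      and only if $v_2(n)$ is even. In that case $f$ may be chosen separable.
\item[(2)] If $q$ is even, there is an exceptional $f\in k(X)$ of degree $n$.
      It may be chosen separable if and only if $v_2(n)\ne1$.
\end{enumerate}
\end{thm}

In contrast with the polynomial case, the answer depends only on the parity of
$q$. The existence assertions follow from known examples, so the content of the
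theorem is nonexistence. We do not classify the functions in the degrees that
occur. The Weil bound gives the following counterpart of the original form of
Carlitz's conjecture.

\begin{cor}[Permutation degrees over large fields]
\label{cor:large-fields}
Let $n\geqslant2$, and let $q$ be an odd prime power with
$\sqrt q>2(n-2)^2+1$. Some rational function of degree $n$ over $\F_q$ permutes
$\PP(\F_q)$ if and only if $v_2(n)$ is even.
\end{cor}

\begin{proof}
In this range the permutation rational functions of degree $n$ are exactly the
exceptional ones \cite[Lemma~1.6]{DZ}. Apply Theorem~\ref{main}(1).
\end{proof}

Section~\ref{sec:monodromy} reduces Theorem~\ref{thm:parity} to affine groups
of degree $2^d$ with $d$ odd. Theorem~\ref{thm:coset} is proved in
Section~\ref{sec:cosets}. Odd dimension forces a prime $r\geqslant7$ to divide
the order of $\sigma$ modulo $H$, and the normal subgroups that can account for
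this prime either have many regular vectors or permit induction.
Section~\ref{sec:homogeneous} excludes a homogeneous translation module by
comparing seven double covers. Section~\ref{sec:inhomogeneous} excludes the
other modules by a positivity argument with Lefschetz numbers. The examples are
collected in Section~\ref{sec:existence}.

\section{Monodromy reduction and nonaffine groups}
\label{sec:monodromy}

Let $f\in k(X)$ be separable of degree $n>1$, and let $x$ be transcendental
over $k$. The \emph{arithmetic monodromy group} $A_f$ is the Galois group of
the Galois closure of $k(x)/k(f(x))$. The \emph{geometric monodromy group}
$G_f$ is its normal subgroup of elements fixing all constants. Both act
faithfully and transitively on the set $\mathcal S$ of the $n$ conjugates of
$x$. Choose $\sigma\in A_f$ inducing the $q$-th power map on constants, so that
$A_f=\langle G_f,\sigma\rangle$. By \cite[Lemma~2.4]{DZ}, the function $f$ is
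indecomposable exactly when $A_f$ is primitive. It is exceptional exactly when
the stabilizers of $x$ in $A_f$ and $G_f$ have a single common orbit on
$\mathcal S$. We use the following well-known reformulation.

\begin{lem}
\label{lem:one-fixed-point}
The function $f$ is exceptional if and only if every element of $\sigma G_f$
fixes exactly one point of $\mathcal S$.
\end{lem}

\begin{proof}
On a finite $A_f$-set, the average number of fixed points of the elements of
$\sigma G_f$ is the number of $\sigma$-stable $G_f$-orbits. On $\mathcal S$
this number is $1$. On $\mathcal S\times\mathcal S$ it is the number of common
orbits of the two stabilizers. Thus $f$ is exceptional exactly when the number
of fixed points on $\mathcal S$, which has mean one, has variance zero.
\end{proof}

We need two consequences of the classification of finite simple groups. The
first is that every nonabelian finite simple group $T$ has a conjugacy class of
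involutions invariant under $\Aut(T)$ \cite[Lemma~12.1]{FGS}. The second is the
following part of \cite[Theorem~1.5]{GMS}.

\begin{thm}[Guralnick--M\"uller--Saxl]
\label{thm:GMS}
Let $A$ be an almost simple primitive group with socle $L$, and let $L_1$ be a
point stabilizer in $L$. Suppose that, for some $y\in A$, every element of $yL$
fixes exactly one point. Then one of the following holds.
\begin{enumerate}
\item[(1)] $L$ is of Lie type, and $L_1$ is a subfield subgroup of the same
      type, for a subfield of odd index.
\item[(2)] $L=\PSL_2(Q)$ with $Q=2^a$ or $3^a$ and $a$ odd, and $L_1$ is
      dihedral of index $Q(Q-1)/2$.
\item[(3)] $L=\PSL_2(Q)$ with $Q$ an odd square, and $L_1$ is dihedral of index
      $Q(Q+1)/2$.
\item[(4)] $L=\operatorname{Sz}(2^a)$, and $L_1$ is the normalizer of a Sylow
      $5$-subgroup.
\item[(5)] $L=\operatorname{PSU}_3(2^a)$ with $a$ odd, and $L_1$ is the
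      stabilizer of a decomposition into three orthogonal nonsingular lines.
\end{enumerate}
\end{thm}

\begin{prop}
\label{prop:nonaffine}
Let $A$ be a primitive group of degree $n$ with nonabelian socle $N$. Suppose
that, for some $\sigma\in A$, every element of $\sigma N$ fixes exactly one
point. Then $v_2(n)$ is even.
\end{prop}

\begin{proof}
The group $N$ is a power of a nonabelian simple group $T$, so it has an
$\Aut(N)$-invariant class of involutions. Hence some element of $\sigma N$
centralizes an involution of $N$. This involution fixes the unique fixed point
of that element, so $N$ is not regular. By the O'Nan--Scott theorem \cite{LPS},
$A$ lies in a wreath product $B\wr S_m$ in product action on $\Delta^m$, with
$m\geqslant1$. Here $B$ is primitive on $\Delta$, of almost simple or simple
diagonal type, and $N=L^m$ for the socle $L$ of $B$.

The element $\sigma$ permutes the $m$ coordinates. Choose one coordinate in
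each cycle, and call the element of $B$ induced there by $\sigma^c$, where $c$
is the length of the cycle, its return map. The number of fixed points of
$\sigma$ is the product of the numbers of fixed points of the return maps. Let
$y$ be one of them. Multiplying $\sigma$ by elements of $L$ in the
corresponding coordinate replaces $y$ by an arbitrary element of $yL$. Thus
every element of $yL$ has exactly one fixed point on $\Delta$. It suffices to
show that $v_2(|\Delta|)$ is even.

Suppose that $B$ is of diagonal type. Then $L=T^j$ and $\Delta=L/D$, where $D$
is the diagonal subgroup. We may assume that $y$ fixes the coset $D$. It then
acts by a permutation $\pi$ of the $j$ coordinates together with one
automorphism $\alpha$ of $T$ in all coordinates. After multiplying $y$ by an
element of $D$, we may assume that $\alpha$ fixes an involution $z$. For a
nonempty proper subset $J\subset\{1,\ldots,j\}$, let $z_J\in L$ have entry $z$
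on $J$ and $1$ elsewhere. Then $z_JD=z_{J^c}D\ne D$, and $y$ sends $z_JD$ to
$z_{\pi J}D$. Hence $\pi J$ is never $J$ or its complement $J^c$. It follows
that $\pi$ is a $j$-cycle and that $j$ is odd. Thus $|\Delta|=|T|^{j-1}$ is a
square.

Suppose that $B$ is almost simple, and apply Theorem~\ref{thm:GMS}. In case
(1), let $\F_Q$ be the subfield and $b$ its index. If $Q$ is even, then
$v_2(|L|)=b\,v_2(|L_1|)$, so $v_2(|\Delta|)$ is a multiple of $b-1$. If $Q$ is
odd, then $v_2(Q^{bi}\pm1)=v_2(Q^i\pm1)$ for all $i$, and the order formulas
show that $|\Delta|$ is odd. In case (2), $v_2(|\Delta|)$ is $a-1$ or $0$, and
in case (3) it is $0$. In cases (4) and (5), $v_2(|L_1|)$ is $2$ and $1$
respectively, so $v_2(|\Delta|)$ is $2a-2$ and $3a-1$. All these values are
even.
\end{proof}

\begin{cor}
\label{cor:affine}
Let $f\in k(X)$ be separable, indecomposable, and exceptional of degree $n$,
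with $v_2(n)$ odd. Then $\mathcal S$ may be identified with an $\F_2$-vector
space $V$ of odd dimension, and $\sigma$ may be chosen in $\GL(V)$, so that
\[
 G_f=V\rtimes H,\qquad A_f=V\rtimes\langle H,\sigma\rangle,
 \qquad H\leq\GL(V).
\]
Moreover $\sigma$ normalizes $H$, the group $\langle H,\sigma\rangle$ is
irreducible, and $\sigma H$ is fixed-point-free.
\end{cor}

\begin{proof}
A nonabelian socle of $A_f$ would be perfect, hence contained in $G_f$. This is
excluded by Lemma~\ref{lem:one-fixed-point} and
Proposition~\ref{prop:nonaffine}. Thus $A_f$ is affine, and its translation
group $V$ has order $n=2^d$ with $d$ odd. Since $V$ is the unique minimal
normal subgroup of $A_f$, it lies in $G_f$. Multiply $\sigma$ by a translation
so that it fixes $0$. The last assertions then follow from primitivity and
Lemma~\ref{lem:one-fixed-point}.
\end{proof}

We call the $\F_2H$-module $V$ the \emph{translation module} of $f$. A module
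is \emph{homogeneous} if it is a direct sum of isomorphic irreducible modules.

\section{Fixed-point-free cosets and uniform subspaces}
\label{sec:cosets}

Throughout this section $V$ is an $\F_2$-vector space of odd dimension. We give
three sources of uniform subspaces, namely fields of endomorphisms, regular
vectors, and induction, and then show that one of them is always available.

\begin{lem}
\label{lem:field}
Let $H\leq\GL(V)$. If $\End_H(V)$ has a subfield $K$ containing the identity
with $[K:\F_2]\geqslant3$, then $V$ has an $H$-uniform subspace.
\end{lem}

\begin{proof}
For $v\ne0$, all nonzero vectors of $Kv$ have the same stabilizer as $v$.
\end{proof}

In the next two lemmas, $A\leq\GL(V)$, and $N$ is a nonabelian normal subgroup
of $A$ for which $V$ is homogeneous. Fix an irreducible $\F_2N$-submodule $M$
of $V$, and put
\[
 K:=\End_N(M),\qquad Q:=|K|,\qquad e:=\dim_KM.
\]
Both $e$ and $[K:\F_2]$ divide $\dim V$ and are therefore odd. The $KN$-module
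$M$ is faithful and absolutely irreducible. Let $\nu$ be the least $K$-rank of
$x-1$ on $M$, for $x\in N\setminus Z(N)$.

\begin{lem}[Regular vectors]
\label{lem:regular}
Suppose that $N$ is perfect, or extraspecial of odd prime exponent. If
$e\geqslant6$ and
\begin{equation}
\label{eq:regular}
 14\,e\,|\Aut(N)|<Q^{\nu/2},
\end{equation}
then $V$ has an $A$-uniform subspace.
\end{lem}

\begin{proof}
The stabilizer $A_M$ of $M$ in $A$ acts $K$-semilinearly on $M$. Let $\bar A$
be the quotient of $A_M$ by the subgroup acting on $M$ by scalars in $K$. That
subgroup contains $C_{A_M}(N)$, so $|\bar A|\leqslant|\Aut(N)|$. Call a nonzero
$m\in M$ \emph{regular} if the line $Km$ has trivial stabilizer in $\bar A$.

If $g\in A$ fixes a nonzero $m\in M$, then the irreducible $N$-modules $gM$ and
$M$ meet, so $g\in A_M$. If $m$ is regular, then $g$ acts on $M$ as a scalar,
which must be $1$. Thus all regular vectors have the same stabilizer in $A$,
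namely the pointwise stabilizer of $M$.

Let $g\in A_M$ be nonscalar on $M$. We claim that at most $eQ^{e-\nu/2}$
vectors span a line fixed by $g$. Suppose first that $g$ is $K$-linear. It
suffices to show that $\operatorname{rank}(g-\lambda)\geqslant\nu/2$ for every
eigenvalue $\lambda\in K$. If $[g,x]\notin Z(N)$ for some $x\in N$, then on $M$
\[
 \nu\leqslant\operatorname{rank}([\lambda^{-1}g,x]-1)
 \leqslant2\operatorname{rank}(g-\lambda).
\]
Otherwise $g$ acts trivially on $N/Z(N)$. For perfect $N$ it would then
centralize $N$ and be scalar. For extraspecial $N$ it induces an inner
automorphism, so it acts as a scalar multiple of some $x\in N\setminus Z(N)$.
Every eigenvalue of $x$ is the scalar by which some element of $Z(N)$ acts.
Hence $\operatorname{rank}(g-\lambda)\geqslant\nu$ in this case.

Suppose next that $g$ induces a nontrivial automorphism of $K$. Its fixed field
$K_0$ has at most $Q^{1/3}$ elements, because $[K:\F_2]$ is odd. For each
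$\lambda\in K^\times$, the solutions of $gm=\lambda m$ form a $K_0$-space of
dimension at most $e$. The number of vectors in question is therefore at most
$Q^{1+e/3}\leqslant Q^{e/2}\leqslant Q^{e-\nu/2}$. This proves the claim.

By \eqref{eq:regular}, fewer than $Q^e/14\leqslant(Q^e-1)/7$ nonzero vectors of
$M$ fail to be regular. On average, a three-dimensional $\F_2$-subspace of $M$
thus contains fewer than one such vector. A subspace containing none is
$A$-uniform.
\end{proof}

\begin{lem}[Three families of normal subgroups]
\label{lem:three-families}
The space $V$ has an $A$-uniform subspace in each of the following cases.
\begin{enumerate}
\item[(1)] $N$ is extraspecial of odd prime exponent, and $|N|\ne7^3$.
\item[(2)] $N$ is a central product of $t\geqslant7$ quasisimple groups
      permuted transitively by $A$.
\item[(3)] $N$ is a central product of $t\leqslant6$ quasisimple groups
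      permuted transitively by $A$, their simple quotient $T$ is of Lie type in
      odd characteristic, and $|\Out(T)|$ has a prime divisor $r\geqslant7$.
\end{enumerate}
\end{lem}

\begin{proof}
We verify the hypotheses of Lemma~\ref{lem:regular}.

In (1), write $|N|=s^{1+2a}$. The prime $s$ divides $Q-1$, so $2$ has odd order
modulo $s$. Hence $s=7$ or $s\geqslant23$. We have
\[
 e=s^a\geqslant23,\qquad \nu=e-e/s\geqslant6e/7,\qquad Q>s.
\]
Moreover $|\Aut(N)|=s^{2a}(s-1)|\operatorname{Sp}_{2a}(s)|<s^{2a^2+3a+1}$ and
$14e<s^{a+2}$. Thus \eqref{eq:regular} follows from
$2a^2+4a+3\leqslant3s^a/7$. This holds for $a=1$ and $s\geqslant23$, and for
$a\geqslant2$ and $s\geqslant7$.

In (2) and (3), let $L_1,\ldots,L_t$ be the quasisimple factors and $T$ their
simple quotient. Since $N$ is perfect, $|\Aut(N)|\leqslant|\Aut(T)|^t\,t!$.
Over $\bar K$, the module $M$ is a tensor product $M_1\otimes\cdots\otimes M_t$
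of faithful irreducible $L_i$-modules. All $L_i$-constituents of
$V\otimes_{\F_2}\bar K$ are Galois conjugates of $M_i$, and $A$ is transitive
on the $L_i$. The $M_i$ therefore have a common dimension $j$. Thus $e=j^t$,
and $j\geqslant3$ is odd.

Let $c\geqslant1$ be the least codimension of an eigenspace on $M_i$ of a
noncentral element of $L_i$, taken over all $i$. Then
\begin{equation}
\label{eq:nu}
 \nu\geqslant c\,j^{t-1}.
\end{equation}
Indeed, let $x=x_1\cdots x_t\in N$ with, say, $x_1$ noncentral.
Triangularizing $x_2\otimes\cdots\otimes x_t$ makes $x-1$ block triangular,
with $j^{t-1}$ diagonal blocks of the form $\mu x_1-1$.

Consider (2). As $j^{t-1}$ is odd, an element of $L_i$ has the same trace on
$M_i$ as on $M$. These traces lie in $K$, so $M_i$ is realizable over $K$ and
$|T|<Q^{j^2}$. Since $T$ is generated by two elements,
$|\Aut(T)|\leqslant|T|^2$. For $t\geqslant7$ and $j\geqslant3$ we obtain
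\[
 \log_Q\bigl(14e|\Aut(N)|\bigr)\leqslant4+tj+2tj^2+t^2
 <\frac{t^2j^2}2\leqslant\frac{j^{t-1}}2\leqslant\frac\nu2.
\]

Consider (3). Let $q_0$ be the usual field parameter of $T$, and let $l$ be the
rank of the ambient algebraic group. Either $r$ divides the degree of
$\F_{q_0}$ over its prime field, or $T$ has type $A_l$ or ${}^2\!A_l$ and $r$
divides $\gcd(l+1,q_0\mp1)$. Hence
\[
 q_0\geqslant3^7,\qquad\text{or}\qquad l\geqslant6\ \text{ and }\ q_0\geqslant13.
\]
In this range we have the following three bounds.
\begin{enumerate}
\item[(i)] The lower bounds of Landazuri--Seitz \cite{LS} for projective
      representations in cross characteristic give $j\geqslant(q_0^l-1)/2$.
\item[(ii)] By Guralnick--Saxl \cite[\S\S3--5]{GS}, every nonidentity element
      of $T$ has $2l+4$ conjugates that generate $T$. Corresponding eigenspaces
      of such conjugates in $L_i$ have zero intersection on $M_i$, so
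      $c\geqslant j/(2l+4)$.
\item[(iii)] The ambient algebraic group has dimension at most $4l^2$, and the
      group of field and graph automorphisms has order at most $q_0$. Hence
      $|\Aut(T)|\leqslant q_0^{5l^2}$.
\end{enumerate}
Put $\lambda:=\log_2(2j+1)$. By (i), (iii), and $t\leqslant6$,
\[
 \log_2\bigl(14e|\Aut(N)|\bigr)\leqslant t\bigl(7+(5l+1)\lambda\bigr).
\]
By (ii) and \eqref{eq:nu}, $\nu/2\geqslant j^t/(4l+8)\geqslant tj/(4l+8)$. It
remains to check that
\[
 (4l+8)\bigl(7+(5l+1)\lambda\bigr)<j.
\]
If $l=1$, then $j\geqslant1093$, and $12(7+6\lambda)<j$ in this range. If
$l\geqslant2$, then $j>2\cdot10^6$ and $l\leqslant\lambda$, and
$(4\lambda+8)(7+\lambda+5\lambda^2)<j$ in this range.
\end{proof}

Groups of Lie type in characteristic two are handled by induction. For
$H\leq\GL(V)$ and $\sigma$ normalizing $H$, call a proper subspace $U\subset V$
\emph{inductive} if:
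\begin{enumerate}
\item[(U1)] $\dim U$ is odd, and the stabilizer $H_U$ is irreducible on $U$;
\item[(U2)] for each $h\in H$, either $hU=U$ or $hU\cap U=0$;
\item[(U3)] some element of $\sigma H$ stabilizes $U$.
\end{enumerate}

\begin{lem}[Highest-weight vectors]
\label{lem:highest-weight}
Let $H\leq\GL(V)$ be irreducible and normalized by $\sigma$. Let $N\leq H$ be
normal in $\langle H,\sigma\rangle$, with $V$ homogeneous for $N$. Suppose that
$N$ is a nontrivial central product of quasisimple quotients of simply
connected groups of Lie type in characteristic $2$. Then $V$ has an inductive
subspace.
\end{lem}

\begin{proof}
With $M,K,e$ as above, write $V=M\otimes_KM'$, where $N$ acts on the first
factor. Let $S$ be a Sylow $2$-subgroup of $N$. We use the following theorem of
Curtis \cite[\S\S4--6]{Curtis}. In an absolutely irreducible module for a group
of Lie type in its defining characteristic, the fixed space of a Sylow subgroup
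for that characteristic is a line. The module is determined by the character of
the Borel subgroup on this line and by the parabolic subgroup stabilizing it.

Applying this to the tensor factors of $M$ shows that $M^S$ is a $K$-line. The
scalars by which $N_N(S)$ acts on it generate $K$. Otherwise a nontrivial
automorphism of $K$ would preserve both the character and the parabolic
subgroups, and so would carry $M$ to an isomorphic $KN$-module. This is
impossible: the sum $M\otimes_{\F_2}K$ of the Galois conjugates of $M$ has the
commutative endomorphism algebra $K\otimes_{\F_2}K$.

Put $U:=V^S=M^S\otimes_KM'$. Its dimension $(\dim V)/e$ is odd and less than
$\dim V$. Each translate of $U$ by $H$ has the form $M^{S'}\otimes_KM'$ for a
Sylow $2$-subgroup $S'$ of $N$, which gives (U2). By Sylow's theorem, some
element of $\sigma N$ normalizes $S$, which gives (U3).

Finally, put $P:=N_H(S)\leq H_U$, so that $H=NP$ by the Frattini argument. A
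nonzero $P$-submodule of $U$ is stable under $N_N(S)$, hence under $K$, and so
equals $M^S\otimes_KM''$ for a $K$-subspace $M''\subseteq M'$. The $N$-module
it generates is $M\otimes_KM''$, and this is stable under $NP=H$. Hence
$M''=M'$, which gives (U1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coset}]
Take a counterexample with $\dim V$ minimal, and put
$A:=\langle H,\sigma\rangle$. Then $V$ has no $A$-uniform subspace either. The
field $\End_H(V)$ has odd degree, so it equals $\F_2$ by Lemma~\ref{lem:field}.

\smallskip
\noindent\emph{Primitivity.}
There is no inductive subspace $U$. Indeed, by (U1), (U3), and minimality, such
a $U$ would contain an $H_U$-uniform subspace. By (U2), the stabilizer in $H$
of a nonzero vector of $U$ lies in $H_U$, so this subspace would be
$H$-uniform.

If $A$ permuted the summands of a nontrivial direct decomposition of $V$, then
$H$ would permute them transitively, and each summand would be inductive. Hence
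$A$ is a primitive linear group. By Clifford's theorem, $V$ is homogeneous for
every normal subgroup of $A$.

\smallskip
\noindent\emph{A prime $r\geqslant7$.}
Let $\pi$ be the set of prime divisors of $|A/H|$. The $\pi$-part of $\sigma$
lies in $\sigma H$, so it does not have the eigenvalue $1$. Since $\dim V$ is
odd, it has an eigenvalue $\zeta$ of odd degree $j$ over $\F_2$. Let $r$ be a
prime dividing the order of $\zeta$. Then $r$ divides both $|A/H|$ and $2^j-1$.
As $j$ is odd, $r\geqslant7$.

\smallskip
\noindent\emph{The normal structure.}
Let $Z$ be a maximal abelian normal subgroup of $A$, and put $A_0:=C_A(Z)$. By
homogeneity, $Z$ spans a field $F\subseteq\End(V)$. In particular $Z$ is
cyclic, and $A/A_0$ embeds in $\operatorname{Gal}(F/\F_2)$. Since
$\End_H(V)=\F_2$, the group $H$ induces the whole Galois group. Hence $A=HA_0$,
and some $h\in H$ satisfies $hzh^{-1}=z^2$ for all $z\in Z$. Therefore
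$z=hzh^{-1}z^{-1}\in H$ for all $z\in Z$. It follows that $A/H$ is a quotient
of $A_0/Z$, and so
\begin{equation}
\label{eq:chief}
 \text{$A$ has a chief factor of order $r$ between $Z$ and $A_0$.}
\end{equation}

Let $F^*$ be the generalized Fitting subgroup of $A_0$. By maximality of $Z$,
every abelian normal subgroup of $A$ contained in $A_0$ lies in $Z$. In
particular $C_{A_0}(F^*)=Z(F^*)=Z$. Irreducibility gives $O_2(A_0)=1$. For an
odd prime $s$, all characteristic abelian subgroups of $O_s(A_0)$ lie in $Z$.
By a theorem of P.~Hall \cite[Satz~III.13.10]{Huppert}, either $O_s(A_0)\leq Z$,
or $O_s(A_0)$ is the product of a subgroup of $Z$ and a characteristic
extraspecial subgroup of exponent $s$. Consequently
\[
 F^*=ZN_1\cdots N_u,
\]
where the $N_i$ are pairwise commuting normal subgroups of $A$. Each $N_i$ is
either extraspecial of odd prime exponent, or the product of an $A$-orbit of
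components. An element of $A_0$ inducing an inner automorphism on every $N_i$
lies in $F^*C_{A_0}(F^*)=F^*$. Hence $A_0/F^*$ embeds in $\prod_i\Out(N_i)$.

By Lemma~\ref{lem:three-families}(1), an extraspecial $N_i$ has order $7^3$. In
that case $A$ has no invariant line in $N_i/Z(N_i)$, because the preimage of
such a line would be an abelian normal subgroup not contained in $Z$. Thus
every chief factor of $A$ between $Z$ and $F^*$ is nonabelian or of order $49$.
By \eqref{eq:chief} and the Jordan--H\"older theorem, there is an $N=N_i$ such
that the image $R$ of $A_0$ in $\Out(N)$ has a composition factor of order $r$.

\smallskip
\noindent\emph{The contradiction.}
Suppose that $N$ is extraspecial. Then $R\leq\SL_2(7)$, so $r=7$. Two distinct
Sylow $7$-subgroups generate $\SL_2(7)$, which has no composition factor of
order $7$. Hence $R$ has a unique Sylow $7$-subgroup. Its fixed line in
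$N/Z(N)$ is $A$-invariant, which we have excluded.

Thus $N$ is a product of $t$ components with simple quotient $T$. By
Lemma~\ref{lem:three-families}(2), $t\leqslant6$. Since $\Out(N)$ embeds in
$\Out(T)\wr S_t$, the prime $r$ divides $|\Out(T)|$. The alternating groups,
the sporadic groups, the Tits group, and the groups of Lie type with an
exceptional Schur multiplier have no outer automorphism of prime order at least
$7$. So the components are quotients of simply connected groups of Lie type,
and their characteristic is $2$ by Lemma~\ref{lem:three-families}(3). Finally
$N\leq H$, because $N$ is perfect and $A/H$ is cyclic.
Lemma~\ref{lem:highest-weight} now gives an inductive subspace, a
contradiction.
\end{proof}

\section{Affine maps with a homogeneous translation module}
\label{sec:homogeneous}

In this section and the next, $q$ is odd, and $f,V,H,\sigma$ are as in
Corollary~\ref{cor:affine}. Put $G:=G_f=V\rtimes H$ and $n:=|V|$. Let
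$\mathcal C$ be the smooth projective curve over $\bar k$ belonging to the
geometric Galois closure of $f$. Then $G$ acts faithfully on $\mathcal C$, and
$f$ is the map $\mathcal C/H\to\mathcal C/G$. We write $\gen$ for the genus.

For $1\ne g\in G$, let $\Lambda(g)\geqslant0$ be the number of fixed points of
$g$ on $\mathcal C$, counted with their intersection multiplicities. Thus
$\Lambda(g)>0$ exactly when $g$ lies in an inertia group. Let $\eta$ be the
character of $G$ on $H^1(\mathcal C,\mathbb Q_\ell)$, where $\ell\ne p$. For
$1\ne g\in G$ and $J\leq G$, one has
\begin{equation}
\label{eq:weil}
 \eta(1)=2\gen(\mathcal C),\qquad \eta(g)=2-\Lambda(g),\qquad
 \langle\eta,\Ind_J^G1\rangle=2\gen(\mathcal C/J).
\end{equation}
These formulas do not require tameness; see \cite[Chapter~VI, \S4]{Serre}. Let
$\Pi:=\Ind_H^G1$ be the permutation character of $G$ on $V$. Since
$\mathcal C/H$ has genus zero,
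\begin{equation}
\label{eq:orthogonal}
 \text{$\eta$ is orthogonal to every constituent of $\Pi$.}
\end{equation}

\begin{prop}[Seven double covers]
\label{prop:seven}
The dual space $V^*$ has no $H$-uniform subspace.
\end{prop}

\begin{proof}
Suppose that $U\subseteq V^*$ is uniform, with common stabilizer $J\leq H$. Let
$U^\perp\subseteq V$ be its annihilator. For $0\ne\chi\in U$, put
\[
 Y:=\mathcal C/(VJ),\qquad Y_\chi:=\mathcal C/\bigl((\ker\chi)J\bigr).
\]
Since $J$ acts trivially on $V/U^\perp$, the cover
$\mathcal C/(U^\perp J)\to Y$ is Galois with group
$V/U^\perp\cong(\mathbb Z/2\mathbb Z)^3$. Its seven quadratic subcovers are the
maps $Y_\chi\to Y$.

Define a linear character of $VJ$ by $\varepsilon_\chi(vh):=(-1)^{\chi(v)}$. As
$VJ$ is the full stabilizer of $\chi$ in $G$, the character
$\Ind_{VJ}^G\varepsilon_\chi$ is irreducible. Its restriction to $H$ is
$\Ind_J^H1$, so it is a constituent of $\Pi$. By \eqref{eq:weil} and
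\eqref{eq:orthogonal},
\[
 2\gen(Y_\chi)-2\gen(Y)=\langle\eta,\Ind_{VJ}^G\varepsilon_\chi\rangle=0.
\]
The double cover $Y_\chi\to Y$ is tame. By Riemann--Hurwitz it therefore has
exactly $2-2\gen(Y)$ branch points, and $\gen(Y)\leqslant1$.

If $\gen(Y)=1$, we obtain seven distinct connected unramified double covers of
$Y$, whereas there are only three. If $\gen(Y)=0$, there are exactly $14$ pairs
$(\chi,y)$ such that $Y_\chi\to Y$ is branched at $y$. But each nontrivial
inertia group in $V/U^\perp$ has order two, and exactly four of the seven
$\chi$ are nontrivial on it. The number of pairs is therefore divisible by $4$,
a contradiction.
\end{proof}

\begin{cor}
\label{cor:homogeneous}
The translation module $V$ is not homogeneous.
\end{cor}

\begin{proof}
Otherwise $V^*\cong W^a$ with $W$ irreducible and $a$ odd. If $a\geqslant3$,
then $\End_H(V^*)$ contains the algebra of $a\times a$ matrices over $\F_2$,
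hence the field $\F_{2^a}$, and Lemma~\ref{lem:field} applies. If $a=1$, then
Theorem~\ref{thm:coset} applies to $V^*$, because a linear map has fixed spaces
of equal dimension on $V$ and $V^*$. In both cases $V^*$ has an $H$-uniform
subspace, contrary to Proposition~\ref{prop:seven}.
\end{proof}

\section{Affine maps without a homogeneous translation module}
\label{sec:inhomogeneous}

Keep the notation of Section~\ref{sec:homogeneous}. By Clifford's theorem and
Corollary~\ref{cor:homogeneous},
\[
 V=V_1\oplus\cdots\oplus V_w,\qquad w\geqslant3\text{ odd},
\]
where the $V_i$ are the homogeneous components for $H$, and $\sigma$ permutes
them cyclically. The component of the trivial module would be $\sigma$-stable,
so it does not occur. Hence $\dim V_i\geqslant3$ and $n\geqslant2^9$.

Write $\fix(g)$ for the number of fixed points of $g$ on $V$. We use three
elementary facts about affine permutations of a finite $\F_2$-space.
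\begin{enumerate}
\item[(A1)] A group with an orbit of odd length has a fixed point, namely the
      sum of that orbit.
\item[(A2)] An element has a fixed point if and only if its $2$-part does. This
      follows by applying (A1) to its odd part, acting on the fixed set of the
      $2$-part.
\item[(A3)] A nonidentity element fixes at most half of the points. Unless it
      is an involution, it fixes at most a quarter of them.
\end{enumerate}

For a branch point $\beta$ of $f$, let $\delta(\beta)$ be the sum of the
different exponents at the points above $\beta$. These points correspond to the
orbits on $V$ of an inertia group $I$ at $\beta$. An orbit of length $e$
contributes $e-1$ if $p\nmid e$, and at least $e$ otherwise. By
Riemann--Hurwitz and (A3),
\begin{equation}
\label{eq:RH}
 \sum_\beta\delta(\beta)=2n-2,\qquad \delta(\beta)\geqslant n/4.
\end{equation}
Since $p$ is odd, the Sylow $2$-subgroups of $I$ are cyclic. If
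$\beta\in\PP(\F_{q^m})$, then some element of $\sigma^mG$ normalizes $I$,
because $G$ is transitive on the points of $\mathcal C$ above $\beta$.

Call $\beta$ \emph{deranged} if some element of $I$ has no fixed point on $V$.

\begin{lem}[Deranged branch points]
\label{lem:deranged}
Every deranged branch point lies in $\PP(\F_{q^2})$.
\end{lem}

\begin{proof}
We first show that no $\beta\in\PP(k)$ is deranged. Let $S$ be a Sylow
$2$-subgroup of $I$. By Sylow's theorem, some $\tau\in\sigma G$ normalizes $S$.
Let $v$ be the unique fixed point of $\tau$. If $S$ does not fix $v$, let $S'$
be the subgroup of $S$ containing the stabilizer of $v$ with index two. Since
$S$ is cyclic, $\tau$ normalizes $S'$. It therefore preserves the two-point
orbit $S'v$ and fixes both of its points, which is impossible. Hence $S$ fixes
$v$, and every element of $I$ has a fixed point by (A2).

At a deranged point all inertia orbits have even length by (A1), so
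$\delta(\beta)\geqslant n/2$. By \eqref{eq:RH} there are at most three deranged
points, and Frobenius permutes them without fixed points. It remains to exclude
three conjugate points. In that case each of the three has
$\delta(\beta)<2n/3$, and the other branch points contribute less than $n/2$ in
total.

Suppose that some branch point has a nontrivial wild inertia group $P$. Every
point of $V$ not fixed by $P$ lies in an inertia orbit of length divisible by
$p$. By (A3) this branch point contributes at least $3n/4$, which is too much.
Hence $f$ is tame.

Let $g$ generate an inertia group at a deranged point $\beta$. It has more than
$n/3$ cycles. All of them have even length, so their number is at most
$(n+\fix(g^2))/4$. Thus $\fix(g^2)>n/3$. If $g^2\ne1$, then $\fix(g^2)=n/2$ and
$g^4=1$, whence $\delta(\beta)=5n/8$. The other branch points then contribute
$n/8-2$. This is positive and less than $n/4$, contrary to \eqref{eq:RH}.

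Therefore $g^2=1$, and the other branch points contribute $n/2-2$. By
\eqref{eq:RH} there is exactly one of them, and its inertia generator $h$ has
$n/2+2$ cycles. By (A3) and the orbit-counting lemma, a cyclic group of order
four or of odd prime order has at most $n/2$ orbits. So $h$ is an involution,
and $\fix(h)=4$. But an affine involution with a fixed point has at least
$\sqrt n>4$ fixed points, a contradiction.
\end{proof}

The group $G$ acts by affine maps on each $V_i$, and the $G$-set $V$ is the
product of the $G$-sets $V_i$.

\begin{lem}
\label{lem:all-or-none}
If $1\ne g\in G$ and $\Lambda(g)>0$, then $g$ has a fixed point on every $V_i$
or on none.
\end{lem}

\begin{proof}
We may assume that $g$ has no fixed point on $V$. Then $g$ lies in an inertia
group $I$ at a deranged point. By Lemma~\ref{lem:deranged}, some
$\tau\in\sigma^2G$ normalizes $I$. The $2$-parts of $g$ and $\tau g\tau^{-1}$
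generate subgroups of $I$ of equal order. These are conjugate in $I$, since its
Sylow $2$-subgroups are cyclic. By (A2), the elements $g$ and $\tau g\tau^{-1}$
have fixed points on the same factors $V_i$. The set of these factors is
therefore stable under $\sigma^2$. As $w$ is odd, $\sigma^2$ is transitive on
the factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
An inseparable indecomposable function has degree $p$, so in that case $n=p=2$.
Let $f$ be separable. Then $n$ is a power of $2$ by Corollary~\ref{cor:affine}.
Suppose that $q$ is odd, so that the preceding notation and results apply.

Let $1+\psi_i$ be the permutation character of $G$ on $V_i$, and put
$t_i:=\psi_i/\psi_i(1)$. Then $t_i(g)\leqslant1$, with equality exactly when
$g$ acts trivially on $V_i$. Also $t_i(g)<0$ exactly when $g$ has no fixed
point on $V_i$. We have $\Pi=\prod_i(1+\psi_i)$, and $\Pi$ contains the trivial
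character once. For nonempty $J\subseteq\{1,\ldots,w\}$, the character
$\prod_{i\in J}\psi_i$ is therefore orthogonal to the trivial character. It is
also orthogonal to $\eta$, by \eqref{eq:orthogonal}. Pairing it with $\eta-2$
and using \eqref{eq:weil} gives
\begin{equation}
\label{eq:lefschetz}
 \sum_{g\ne1}\Lambda(g)\prod_{i\in J}t_i(g)=2\gen(\mathcal C)-2.
\end{equation}
The right side does not depend on $J$.

Comparing $J=\{1,2\}$ with $J=\{1,2,3\}$, we obtain
\[
 \sum_{g\ne1}\Lambda(g)\,t_1(g)t_2(g)\bigl(1-t_3(g)\bigr)=0.
\]
By Lemma~\ref{lem:all-or-none} every term is nonnegative, and the term is
positive if $\Lambda(g)>0$ and $g$ has no fixed point on $V$. Hence
$0\leqslant t_i(g)\leqslant1$ for all $i$ whenever $\Lambda(g)>0$.

Comparing $J=\{i\}$ with $J=\{i,j\}$ now gives
\[
 t_i(g)\bigl(1-t_j(g)\bigr)=0\qquad
 \text{whenever $i\ne j$ and $\Lambda(g)>0$.}
\]
If such a $g$ had $t_i(g)>0$, then $t_j(g)=1$ for all $j\ne i$. Exchanging $i$
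and $j$ would give $t_i(g)=1$ as well, and so $g=1$. Thus $t_i(g)=0$ whenever
$\Lambda(g)>0$, and \eqref{eq:lefschetz} yields $\gen(\mathcal C)=1$.

An elementary abelian $2$-group acting faithfully on a curve of genus one has
order at most $8$. Indeed, it contains at most four translations, and negation
is the only involution fixing the origin. This contradicts $|V|\geqslant2^9$.
Hence $q$ is even.
\end{proof}

\section{Existence and the set of degrees}
\label{sec:existence}

It remains to supply examples, all of which are known. An additive polynomial
over $k$ with no nonzero root in $k$ is exceptional. Indeed, it is injective on
$\F_{q^m}$ whenever $m$ is prime to the degrees of its roots over $k$.

\begin{prop}
\label{prop:examples}
There is a separable exceptional function over $k$ of every odd prime degree,
and one of degree $4$. If $q$ is even, there is also one of degree $2^j$ for
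every $j\geqslant2$.
\end{prop}

\begin{proof}
Let $\ell\ne p$ be an odd prime. If $\ell\nmid q-1$, take $X^\ell$. Otherwise
$\ell\nmid q+1$, and a R\'edei function of degree $\ell$ is exceptional; see
\cite[Theorem~4.2]{TangFan}. In odd degree $p$, take $X^p-aX$ with $a\in k$ a
nonsquare.

Let $q$ be odd. The map $x\mapsto x^3-x$ is not injective on $k$, hence not
surjective, so $X^3-X+b$ is irreducible for some $b\in k$. By
\cite[Theorem~1.4]{DZ}, the function
\[
 \frac{X^4+2X^2-8bX+1}{X^3-X+b}
\]
is exceptional of degree $4$. It is separable because $p\nmid4$.

Let $q$ be even and $j\geqslant2$. The map $x\mapsto x^{2^j-1}+x$ vanishes at
both $0$ and $1$, so on $k$ it omits some value $a\in k^\times$. The additive
polynomial $X^{2^j}+X^2+aX$ is then separable and has no nonzero root in $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Degree one is trivial. Compositions of the functions in
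Proposition~\ref{prop:examples} are separable and exceptional. They realize
every $n>1$ with $v_2(n)$ even when $q$ is odd, and every $n>1$ with
$v_2(n)\ne1$ when $q$ is even. For even $q$, composition with $X^2$ realizes
the remaining degrees.

Conversely, write an exceptional $f$ of degree $n>1$ as a composition of
indecomposable exceptional functions. If $q$ is odd, the degree of each factor
has even $v_2$ by Theorem~\ref{thm:parity}, so $v_2(n)$ is even. If $q$ is even
and $v_2(n)=1$, the same theorem shows that some factor has degree $2$. A
separable function of degree $2$ has equal arithmetic and geometric monodromy
groups, and so is not exceptional. This factor is therefore inseparable, and so
is $f$.
\end{proof}

\begin{rem}[The genus-zero condition is needed]
\label{rem:genus-seven}
The following example is modelled on the Fricke--Macbeath curve. Let $q$ be odd
and let $\theta\in\F_{q^7}\setminus\F_q$. Choose a three-dimensional
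shift-invariant subspace of $\F_2^{\mathbb Z/7\mathbb Z}$; its nonzero words
have weight four. Adjoin to $\F_{q^7}(t)$ the square roots of
$\prod_i(t-\theta^{q^i})^{c_i}$, for the words $(c_i)$ in this subspace. The
resulting field is Galois over $\F_q(t)$, and its group is the Frobenius group
$\F_2^3\rtimes\mathbb Z/7\mathbb Z$. The fixed field of a subgroup of order
seven defines a cover of $\PP$ of degree $8$ over $\F_q$, with geometric
monodromy group $\F_2^3$. Every element outside $\F_2^3$ fixes exactly one
sheet, so the cover is exceptional. It has seven branch points with inertia of
order two, and its source has genus seven. Thus Theorem~\ref{thm:parity} does
not extend to arbitrary covers of curves.
\end{rem}

\end{document}
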